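\documentclass[preprint,12pt,3p]{elsarticle}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}

\begin{document}

\begin{frontmatter}

\title{Production of arbitrarily many permanent kink-antikink pairs\\ from pure radiation in the $\phi^4$ model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It is proved that radiation can create kink-antikink pairs in the $\phi^4$ model. For every $n$ we construct a finite-energy solution that tends uniformly to the vacuum as $t\to-\infty$ and contains at least $n$ pairs at all late times. The pairs are predicted from the incoming waves alone: a wave with a slowly varying rapidity profile $a$ leaves the collision with the profile $2-a$, and each hump of $a$ of height $2+e^{-2}$ produces a domain of the opposite vacuum that expands forever. It also follows that, for general small-amplitude initial data, the maximal energy density observed during the collisions does not bound the number of kinks that emerge.
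\end{abstract}

\end{frontmatter}

\section{Introduction}

Kinks carry a topological charge and a finite rest energy, so waves can create them only in pairs and only through a strongly nonlinear process. In the $\phi^4$ model such processes have been studied mainly by simulation. Radiation falling on an existing kink was found to create pairs \cite{Rom}. Production from the vacuum was observed in collisions of breather-like trains by Dutta, Steer and Vachaspati \cite{Dutta}, and in collisions of wave trains by Roma\'nczukiewicz and Shnir \cite{RS}. Demidov and Levkov sampled the productive initial states of a modified model, and pointed out that a simulation cannot certify the survival of a pair as $t\to\infty$ \cite{DL}. Pair creation in oscillon collisions has recently been studied in false-vacuum models \cite{CMM}. Askari, Saadatmand, Dmitriev and Javidan \cite{Askari} proposed to predict the largest possible number of kinks from the maximal energy density reached in the collision, and supported this rule numerically for a two-parameter family of wave trains.

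Analytical results are scarce. Rubakov and Son obtained wave-induced vacuum decay by matched asymptotics in a model with a steep exponential potential \cite{RubSon}. Rigorous studies of the $\phi^4$ equation, such as \cite{KMM,JL}, describe kinks that are already present. We know of no earlier proof that radiation can create even one pair. In this work we prove that it can create any number of them, that they survive forever, and that they can be read off from the incoming wave.

Several ingredients have precedents. Boost-invariant $\phi^4$ dynamics was simulated by Holzwarth \cite{Holz}. Our passage through the light cone is related to the massless matching of \cite{RubSon} and to the free-passage approximation for fast walls \cite{Giblin}. The incoming waves are built by the high-order expansion method of Lindblad and Soffer \cite{LS}, combined with a normal-form correction of the energy \cite{Shatah}. The survival argument is in the spirit of the monotonicity methods of \cite{Graf,MMT}. All the estimates needed here are proved below.

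The model and the incoming waves are introduced in Sec.~\ref{Sec:II}. The results are stated and proved in Sec.~\ref{Sec:III}, and their scope is discussed in Sec.~\ref{Sec:IV}.

\section{The model}\label{Sec:II}

We study the equation
\begin{equation}\label{eq}
\phi_{tt}-\phi_{xx}+W'(\phi)=0,\qquad W(\phi)=\tfrac12(1-\phi^2)^2 .
\end{equation}
Its energy density and total energy are
\[
u=\tfrac12\phi_t^2+\tfrac12\phi_x^2+W(\phi),\qquad U=\int u\,dx ,
\]
and the kink $\tanh x$ has energy $4/3$. The rule of \cite{Askari}, based on the multi-kink simulations of \cite{Marj}, is that the creation of $N$ kinks requires
\begin{equation}\label{rule}
u_{\max}\ge N^2/2 .
\end{equation}

We use global well-posedness of Eq.~(\ref{eq}) and finite speed of propagation. We also use the inequality $u\ge|(1-\phi^2)\phi_x|$. It shows that bounded energy implies bounded $\phi$. It also shows that if an interval of length at least one carries a small energy $\epsilon$, then $\phi$ is within $C\sqrt\epsilon$ of one vacuum on that interval.

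Let $\xi=t-x$ and $\eta=t+x$. In the future and past light cones of the origin put $(t,x)=\pm\tau(\cosh\theta,\sinh\theta)$, and denote the field there by $\phi_\pm(\tau,\theta)$. A Lorentz boost shifts the rapidity $\theta$ by the same amount in both cones, and in both of them
\begin{equation}\label{hyp}
\phi_{\tau\tau}+\tau^{-1}\phi_\tau-\tau^{-2}\phi_{\theta\theta}+W'(\phi)=0 .
\end{equation}
The regular boost-invariant solutions $f(\tau;a)$ are defined by
\begin{equation}\label{ode}
f''+f'/\tau+W'(f)=0,\qquad f(0)=a,\quad f'(0)=0 .
\end{equation}
The quantity $H=f'^2/2+W(f)$ satisfies $H'=-f'^2/\tau$.

Put $a_*=2+e^{-2}$. A \emph{profile} is a smooth function $a(s)$ with $0<a\le a_*$ that equals $1$ outside a bounded interval. The incoming waves will be close to
\begin{equation}\label{f0}
f_0=f\big(\tau;a(\delta\theta)\big)
\end{equation}
in the past cone, with $\delta$ small. If $a$ is even and equals $1$ near $s=0$, they form two mirror-image wave trains that approach the origin from the left and from the right.

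For a smooth solution that equals a vacuum for large $|x|$, define
\[
P_+=\int_{-\infty}^x(W+2\phi_\xi^2)\,dx',\qquad P_-=\int_x^{\infty}(W+2\phi_\eta^2)\,dx' .
\]
Conservation of energy and momentum gives
\begin{equation}\label{dP}
dP_+=-2\phi_\xi^2\,d\xi+W\,d\eta,\qquad dP_-=W\,d\xi-2\phi_\eta^2\,d\eta .
\end{equation}
Hence there is a Lorentz scalar $\Phi$, an Airy stress function, that vanishes at the origin and satisfies $2\,d\Phi=P_+d\xi+P_-d\eta$. It is nondecreasing in $\xi$ and in $\eta$, and
\begin{equation}\label{Phi}
\Phi_{\xi\xi}=-\phi_\xi^2,\quad \Phi_{\eta\eta}=-\phi_\eta^2,\quad \Phi_{\xi\eta}=\tfrac12W,\quad \Phi_{xx}=-u,\quad \Phi_{tt}=-S,
\end{equation}
where $S=u-2W$ is the pressure. In the future cone we set $g=\Phi/\tau\ge0$. For freely expanding waves $g$ measures the mass per unit rapidity.

\section{Analytical results}\label{Sec:III}

\begin{theorem}\label{main}
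Let $a$ be a profile. For all small $\delta>0$ there is a finite-energy solution $\phi=\phi^\delta$ of Eq.~(\ref{eq}) on the whole plane, even in $x$ if $a$ is even, with the following properties.

(a) In the past it is pure radiation:
\[
\sup_x|\phi(t,x)-1|\le C_\delta|t|^{-1/2}\quad(t\le-1),\qquad |\phi_--f_0|\le C\delta^2/\tau\quad(\tau\ge\tau_*),
\]
where $C$ and $\tau_*$ do not depend on $\delta$.

(b) The collision reflects the profile. For each $s$, locally uniformly in $\tau>0$ and $\theta$,
\[
\phi_+(\tau,s/\delta+\theta)\to f\big(\tau;2-a(s)\big)\qquad\text{as }\delta\to0 .
\]
As $\tau\to\infty$, the right-hand side tends to $1$ if $a(s)<2$ and to $-1$ if $a(s)>2$.

(c) Let $s_0<\dots<s_{2n}$, with $a(s_k)=1$ for even $k$ and $a(s_k)=a_*$ for odd $k$. There is $\tau_0$ such that, for small $\delta$, we have $(-1)^k\phi\ge-0.9$ throughout the future sector $\Sigma_k=\{\tau\ge\tau_0,\ |\theta-s_k/\delta|\le1\}$. Consequently, for all $t>0$,
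\begin{equation}\label{domains}
\int_{\{x:\,(t,x)\in\Sigma_k\}}|\phi(t,x)-(-1)^k|^2\,dx\le200\,U,\qquad k=0,\dots,2n .
\end{equation}
\end{theorem}

The sectors widen and separate linearly in time, while the bound (\ref{domains}) stays fixed. At every late time the field therefore passes at least $2n$ times from one vacuum to the other, between ever larger domains. This is what we mean by $n$ permanent kink-antikink pairs. Profiles as in (c) exist for every $n$.

\begin{corollary}\label{cor}
For any $\epsilon,\Lambda>0$ there are $u_*$ and $t_1$ with the following property. For every $n$ there is a smooth mirror-symmetric solution, equal to $1$ for large $|x|$, such that
\[
|\phi-1|\le\epsilon\quad(0\le t\le\Lambda),\qquad u\le u_*\quad(0\le t\le t_1).
\]
At $t=t_1$ it has $n$ intervals of length $\Lambda$ on which $|\phi+1|\le\epsilon$, separated by intervals of length $\Lambda$ on which $|\phi-1|\le\epsilon$.
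\end{corollary}

Thus no bound of the type (\ref{rule}) holds for general small-amplitude data.

The mechanism is simple. The basin of the vacuum $1$ for Eq.~(\ref{ode}) extends from $a=0$ to beyond $a=2$, so the reflection $a\mapsto2-a$ carries part of it into the basin of $-1$. The radiation left in the new domain has a mass per unit rapidity below the kink mass, and we show that this is too little to close the domain again.

\subsection{Boost-invariant oscillations}

\begin{lemma}\label{L1}
(i) If $0<a\le a_*$, then $f>0$ and $|f-1|+|f'|=O(\tau^{-1/2})$.

(ii) If $a=e^{-2}$, then $\limsup_{\tau\to\infty}\tau H<1.26$.

(iii) Parametrize solutions of the differential equation in (\ref{ode}) by $c=(f(1),f'(1))$. Near any compact set of the solutions in (i), the bound in (i) is uniform. There every $c$-derivative of $f$ and $f'$ is $O(\tau^{-1/2+\epsilon})$ for $\tau\ge1$ and every $\epsilon>0$.
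\end{lemma}

\begin{proof}
\emph{A decay estimate.} Put $w=f-1$ and $Y=\tau^{1/2}w$. Then
\begin{equation}\label{Y}
Y''+\big[2f(1+f)+1/(4\tau^2)\big]Y=0 .
\end{equation}
While $f>0$, the function
\[
L=\tfrac12Y'^2+\frac{Y^2}{8\tau^2}+\tau W(f)=\tau H+\tfrac12wf'+\frac{w^2}{4\tau}
\]
satisfies
\begin{equation}\label{Lprime}
L'=W(f)\,\frac{1-f}{1+f}-\frac{w^2}{4\tau^2}.
\end{equation}
Suppose that $f>0$ and $0<L<\tau/2$ at $\tau=\tau_2$. Define $y\in(0,1)$ by $W(1-y)=L/\tau$, that is, $2L=\tau y^2(2-y)^2$. Then $f\ge1-y$, so $L'/L\le y/[\tau(2-y)]$. This inequality is equivalent to $(\tau y^2)'\le0$. The assumptions therefore persist, and
\begin{equation}\label{Lbound}
L(\tau)\le2\tau y^2\le\frac{4L(\tau_2)}{(2-y(\tau_2))^2},\qquad\tau\ge\tau_2 .
\end{equation}
If $f>0$ and $H<1/2$ at some time, both inequalities persist and $L/\tau=H+O(1/\tau)$. Then (\ref{Lbound}) applies with a large $\tau_2$. It gives $|w|+|f'|=O(\tau^{-1/2})$, locally uniformly in the data.

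\emph{Proof of (i).} Consider the set of $a>0$ for which $f$ stays positive up to a time at which $H<1/2$. It is open and contains $(0,\sqrt2)$. Suppose $m$ is the least positive number outside it, and put $Q=f(\cdot\,;m)$. We must show that $m>a_*$.

By continuity and uniqueness $Q>0$, so $H\ge1/2$ for all $\tau$. Initially $Q$ decreases. At a first positive zero of $Q'$ we would have $Q''\ge0$, hence $Q\le1$ and $H<1/2$. So $Q$ decreases to an equilibrium, which must be $0$, and $H\to1/2$. (Up to scaling, $Q$ is the Townes soliton.) Since $H\ge1/2$ means $Q'^2\ge2Q^2-Q^4$, we have $-Q'\ge Q$ for large $\tau$.

Let $z=\tau^2/2$ and $k=-Q_z=-Q'/\tau>0$. Then $(zk)_z=Q^3-Q$ and $k(0)=m^3-m$. The total loss of $H$ is
\begin{equation}\label{loss}
\tfrac12m^2(m^2-2)=\int_0^mk\,dQ ,
\end{equation}
so $m^2>2$. Put $\alpha_0=(3m^2-1)/(2m^2-2)\in(3/2,5/2)$ and take $\alpha\in(\alpha_0,3)$. Define
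\[
\rho=kQ^{-\alpha},\qquad \Omega=z^2Q^{\alpha+1}\rho_z=z^2(Qk_z+\alpha k^2).
\]
Then $\rho\to\infty$ as $z\to\infty$, and differentiation gives
\[
\Omega_z=zkQ^\alpha(\rho-\Gamma),\qquad \Gamma=2(\alpha-1)Q^{1-\alpha}+(4-2\alpha)Q^{3-\alpha}.
\]
The condition $\alpha>\alpha_0$ says that $\rho>\Gamma$ at $z=0$, so $\rho$ initially increases. The derivative $\Gamma_z$ has the sign of $2(\alpha-1)^2-(4-2\alpha)(3-\alpha)Q^2$. It therefore changes sign at most once, from negative to positive.

Suppose $\rho_z$ has a first positive zero $z_1$. Then $\Gamma(z_1)\ge\rho(z_1)>\rho(0)>\Gamma(0)$, so $\Gamma_z>0$ on $[z_1,\infty)$. Just after $z_1$ we have $\rho-\Gamma<0$ and $\Omega<0$. These inequalities persist, since each makes the other quantity decrease. Then $\rho$ is bounded, a contradiction.

Hence $k\ge(m^3-m)(Q/m)^\alpha$. Inserting this in (\ref{loss}) and letting $\alpha\downarrow\alpha_0$ gives $m^4-5m^2+2\ge0$. Therefore
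\[
m^2\ge\tfrac12(5+\sqrt{17})>4.56>a_*^2 .
\]

\emph{Proof of (ii).} By Eq.~(\ref{Y}), $f-1$ has a first zero $\tau_1$ and a second zero $\tau_2$. On $(0,\tau_1)$ the function $f$ increases. Put $r=\sqrt2\,\tau$ and $v=f_r/f$, so that $v_r+v/r+v^2=1-f^2\le1$. The function $\bar v=r/\sqrt{r^2+4}$ satisfies
\[
\bar v_r+\bar v/r+\bar v^2=1+\frac{(\sqrt{r^2+4}-2)^2}{(r^2+4)^{3/2}}\ge1 ,
\]
and comparison gives $v\le\bar v$. Hence $\nu=\log(f/a)\le\sqrt{r^2+4}-2$, that is, $r\ge r_0(\nu)=\sqrt{\nu^2+4\nu}$. At $\tau_1$ we have $\nu=2$, so $\tau_1\ge\sqrt6$.

Next we integrate the identity
\[
\frac{d}{d\tau}\Big[\tau H-\frac{(1-f^2)f'}{4f}\Big]=\frac{1-f^2}{4}\,\frac{f'}{f}\Big(\frac{f'}{f}+\frac1\tau\Big)
\]
over $(0,\tau_1)$. The function $\bar v+1/r$ decreases to $1$, because $16r^4<(r^2+4)^3$. It follows that
\begin{align*}
L(\tau_1)=\tau_1H(\tau_1)&\le\frac{\sqrt2}{4}\int_0^2(1-e^{2\nu-4})\Big(\frac{r_0}{\nu+2}+\frac1{r_0}\Big)d\nu\\
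&\le\frac{\sqrt2}{4}\Big[2\sqrt3-\frac{2\pi}{3}+\log(2+\sqrt3)-\frac{1-e^{-4}}2\Big]<0.78 .
\end{align*}
On $[\tau_1,\tau_2]$ we have $1\le f<\sqrt2$. So $L$ decreases there by (\ref{Lprime}), and the bracket in Eq.~(\ref{Y}) is less than $7$. Sturm comparison gives $\tau_2\ge\sqrt6+\pi/\sqrt7>3.6$. At $\tau_2$, therefore, $y(2-y)=\sqrt{2L/\tau}<2/3$, so $1-y>1/\sqrt3$. Now (\ref{Lbound}) yields
\[
\limsup\tau H=\limsup L\le\frac{3.12}{(1+1/\sqrt3)^2}<1.26 .
\]

\emph{Proof of (iii).} The uniformly bounded variable $Z=Y'+2iY$ satisfies
\[
Z'=2iZ-6\tau^{-1/2}Y^2-2\tau^{-1}Y^3-Y/(4\tau^2).
\]
For large $\tau$, remove the nonresonant monomials by a substitution $\zeta=Z+\tau^{-1/2}p_2+\tau^{-1}p_3$, with $p_j$ homogeneous polynomials of degree $j$ in $Z,\bar Z$. The result is
\[
\zeta'=i\Big(2-\frac{3|\zeta|^2}{8\tau}\Big)\zeta+O(\tau^{-3/2}),
\]
where the bound on the remainder also holds for all its derivatives in $\zeta,\bar\zeta$. Write $\zeta=\chi\exp[i(2\tau-\frac38|\chi|^2\log\tau)]$. The vector field for $\chi$ has $j$th derivatives of size $O(\tau^{-3/2}\log^{j+1}\tau)$, which are integrable. By Gronwall's inequality all $c$-derivatives of $\chi$ are bounded. Undoing the substitutions costs only powers of $\log\tau$.
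\end{proof}

\subsection{The incoming waves}

From now on, constants may depend on the profile. They depend on $\delta$ only when written $C_\delta$, and they never depend on the parameter $T$ below.

\begin{lemma}\label{L2}
There is $\tau_*\ge1$ such that, for small $\delta$ and every $T>\tau_*$, there is a smooth solution $\phi^{\delta,T}$ of Eq.~(\ref{eq}) with the following properties. It equals $1$ for large $|x|$ and is even in $x$ if $a$ is even. It satisfies
\begin{gather}
|\phi_--f_0|\le C\delta^2/\tau\quad(\tau_*\le\tau\le T),\qquad |\phi_--f_0|\le C\delta\quad(\delta\le\tau\le\tau_*),\label{in1}\\
U\le C_\delta,\qquad |\phi-1|\le C_\delta|t|^{-1/2}\quad(-T\le t\le-1).\label{in2}
\end{gather}
In every Lorentz frame with the same origin,
\begin{equation}\label{in3}
\int|x|\,u(0,x)\,dx+\iint_{\text{past cone},\ \tau\le\delta}W\,d\xi\,d\eta\le C\delta .
\end{equation}
\end{lemma}

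\begin{proof}
\emph{Approximate solution.} With $s=\delta\theta$, put $\phi_J=\sum_{j=0}^J\delta^{2j}f_j(\tau,s)$, where for $j\ge1$
\[
\big(\partial_\tau^2+\tau^{-1}\partial_\tau+W''(f_0)\big)f_j=F_j:=\tau^{-2}\partial_s^2f_{j-1}-6f_0\sum_{i+k=j}f_if_k-2\sum_{i+k+l=j}f_if_kf_l .
\]
All summation indices on the right are positive. The homogeneous solutions $\psi_i=\partial f/\partial c_i$ have Wronskian $1/\tau$, and we take
\[
f_j(\tau)=\int_\tau^\infty\big[\psi_1(\tau)\psi_2(\tau')-\psi_2(\tau)\psi_1(\tau')\big]F_j(\tau')\,\tau'\,d\tau' .
\]
By Lemma~\ref{L1}(iii) and induction, $F_j=O(\tau^{-2-j/2+\epsilon})$ and $f_j,\partial_\tau f_j=O(\tau^{-1-j/2+\epsilon})$ for $j\ge1$. The same bounds hold for all their $s$-derivatives. The function $\phi_J-1$ is supported in $|\theta|\le\Theta=C/\delta$.

Let $h_0$ be $\tau^{1/2}$ times the error of $\phi_J$ in Eq.~(\ref{hyp}). With norms in $L^2(d\theta)$,
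\begin{equation}\label{res}
\|h_0\|\le C_J\,\delta^{2J+3/2}\,\tau^{-1-J/2}.
\end{equation}

Define $\phi$ by the Cauchy data of $\phi_J$ on the past hyperbola $\tau=T$. To obtain a Cauchy curve, continue the arc $|\theta|\le\Theta+1$ along its tangents, with vacuum data there. Above the hyperbola we have
\begin{equation}\label{supp}
\phi=1\quad\text{wherever }\min(\xi,\eta)<-Te^\Theta .
\end{equation}
This removes all boundary terms at infinity in what follows.

\emph{The range $\tau\ge\tau_*$.} Write $\phi_-=\phi_J+\tau^{-1/2}R$. Primes now denote $\tau$-derivatives. Set
\[
A=4-\tau^{-2}\partial_\theta^2,\qquad q=12(f_0-1),\qquad \mathcal N^2=\|R'\|^2+\langle AR,R\rangle .
\]
Note that $\tau^{-1/2}\|R\|_\infty\le\mathcal N$. For small $\delta$ we have $|\phi_J-f_0|\le1/\tau$. As long as $\mathcal N\le1/\tau$, therefore,
\[
R''+AR+qR=bR-h_0,\qquad |b|\le C/\tau ,
\]
with $C$ independent of $J$. The coefficient $q$ satisfies $|q|+|q'|\le C\tau^{-1/2}$ and $|q''+4q|\le C/\tau$. The first two $\theta$-derivatives of $q$ and $q'$ are bounded.

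Let $D=(A-1)^{-1}$, so that $AD=1+D$. The operators $D'$, $[D,q]$, $[A,q]D$ and $[A,q']D$ have norm $O(1/\tau)$ on $L^2$. Write $\simeq$ for equality up to $O(\mathcal N^2/\tau+\mathcal N\|h_0\|)$. Then
\begin{align*}
\big(\mathcal N^2+\langle qR,R\rangle\big)'&\simeq\langle q'R,R\rangle,\\
\langle qDR',R'\rangle'&\simeq\langle q'DR',R'\rangle-2\langle q(1+D)R,R'\rangle,\\
-\langle q'DR,R'\rangle'&\simeq4\langle qDR,R'\rangle-\langle q'DR',R'\rangle+\langle q'(1+D)R,R\rangle,\\
\langle q(1-D)R,R\rangle'&\simeq\langle q'(1-D)R,R\rangle+2\langle q(1-D)R,R'\rangle .
\end{align*}
The last three lines add up to $2\langle q'R,R\rangle$. Hence
\[
\mathcal M=\mathcal N^2+\langle qR,R\rangle-\tfrac12\big[\langle qDR',R'\rangle-\langle q'DR,R'\rangle+\langle q(1-D)R,R\rangle\big]
\]
satisfies $\mathcal M'\simeq0$. It is comparable to $\mathcal N^2$ for $\tau\ge\tau_*$ if $\tau_*$ is large. Since $R=R'=0$ at $\tau=T$,
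\[
\mathcal N(\tau)\le C\int_\tau^T(\tau'/\tau)^K\|h_0(\tau')\|\,d\tau' ,
\]
with $K$ independent of $J$ and $\delta$. Multiplying $R$ by $\cosh\theta$ adds to the equation only terms bounded by $C/\tau$ times the corresponding norm $\widetilde{\mathcal N}$. After enlarging $K$, the same inequality thus holds for $\widetilde{\mathcal N}$, with the source $h_0\cosh\theta$.

Fix $J>2K+4$. By (\ref{res}), for small $\delta$ and $\tau_*\le\tau\le T$,
\[
\mathcal N\le\delta^2\tau^{-2},\qquad \widetilde{\mathcal N}\le C_\delta\tau^{-2}.
\]
This closes the bootstrap and proves the first bound in (\ref{in1}). It also gives $|\phi_--1|\le C_\delta\tau^{-1/2}/\cosh\theta\le C_\delta|t|^{-1/2}$ in this range of $\tau$.

The energy flux through the part $|\theta|\ge\theta_0$ of the hyperbola $\tau=\tau_*$ is at most $C_\delta/\cosh\theta_0$. With $\theta_0=0$ this gives $U\le C_\delta$. With $\tau_*\cosh\theta_0=|t|$, it shows that the two half-lines at time $t$ outside that hyperbola carry energy at most $C_\delta/|t|$. This proves (\ref{in2}).

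\emph{The range $\delta\le\tau\le\tau_*$.} Put $\sigma=\log\tau$ and $r=\phi_--f_0$. Then
\[
r_{\sigma\sigma}-r_{\theta\theta}=\partial_\theta^2f_0-e^{2\sigma}\big[W'(f_0+r)-W'(f_0)\big].
\]
Here $\|\partial_\theta^2f_0\|\le C\delta^{3/2}$. The norm $X=\|r\|_{H^1}+\|r_\sigma\|$ is at most $C\delta^{3/2}$ at $\sigma_*=\log\tau_*$. Put $l=1+\sigma_*-\sigma$. While $|r|\le1$, Duhamel's formula for the free wave equation gives
\[
X(\sigma)\le C\delta^{3/2}l^2+Cl\int_\sigma^{\sigma_*}e^{2\sigma'}X(\sigma')\,d\sigma' .
\]
Gronwall's inequality yields $X\le C\delta^{3/2}l^2$, which completes the proof of (\ref{in1}). Since $\partial_\sigma f_0=O(\tau^2)$ and $\partial_\theta f_0=O(\delta)$, it also shows that
\[
\mathcal E:=\int\big[\tfrac12\phi_\sigma^2+\tfrac12\phi_\theta^2+\tau^2W\big]\Big|_{\tau=\delta}d\theta\le C\delta .
\]

Finally, consider the form
\[
\omega=\tfrac12\big(|\xi|\,dP_+-|\eta|\,dP_-\big),\qquad d\omega=\tfrac12(\operatorname{sgn}\xi+\operatorname{sgn}\eta)\,W\,d\xi\wedge d\eta .
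\]
On $t=0$ it equals $|x|u\,dx$, and its integral from left to right along the past hyperbola $\tau=\delta$ is $\mathcal E$. By Stokes' theorem the left-hand side of (\ref{in3}) equals $\mathcal E$, which is boost invariant.
\end{proof}

\subsection{The collision}

\begin{lemma}\label{L3}
Fix $s$ and boost so that the rapidity $s/\delta$ becomes $0$. Let $f=f(\cdot\,;2-a(s))$, and let $H$ be its energy. As $\delta\to0$, uniformly in $T$ and locally uniformly in the open future cone, the solutions of Lemma~\ref{L2} satisfy
\[
\phi\to f(\tau),\qquad g\to\frac1\tau\int_0^\tau\tau'H(\tau')\,d\tau' .
\]
\end{lemma}

\begin{proof}
First we show that the field outside the light cone is close to the vacuum. A point with $\xi\eta=-\rho^2<0$ can be boosted to $t=0$, $|x|=\rho$. By (\ref{in3}) each half-line $|x|\ge1$ carries energy $O(\delta)$, so $|\phi-1|^2\le C\delta$ there. For $\rho<1$ apply the Cauchy--Schwarz inequality to $\int|x|\phi_x^2\,dx\le C\delta$. Together these give
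\begin{equation}\label{side}
|\phi-1|^2\le C\delta\big(1+\log_+(1/\rho)\big).
\end{equation}

Now regard $\phi$ as a function of $(\xi,\eta)$ and integrate $4\phi_{\xi\eta}=-W'(\phi)$ over $[-1,\xi]\times[-1,\eta]$. For $\xi,\eta\ge0$ we obtain
\begin{align*}
\phi(\xi,\eta)&=G(\xi,\eta)-\tfrac14\iint_{[0,\xi]\times[0,\eta]}W'(\phi),\\
G(\xi,\eta)&=\phi(\xi,-1)+\phi(-1,\eta)-\phi(-1,-1)-\tfrac14\iint_{\mathcal R}W'(\phi),
\end{align*}
where $\mathcal R$ is the rest of the rectangle.

By (\ref{side}), each of the first two terms of $G$ tends to $1$, and the parts of $\mathcal R$ outside the light cone contribute $o(1)$. In the square $[-1,0]^2$, the region $\tau\le\delta$ contributes $o(1)$ by (\ref{in3}), because $|W'|\le C(1+W)$. On the rest of the square, (\ref{in1}) and dominated convergence apply. Therefore
\[
\phi(-1,-1)+\tfrac14\iint_{[-1,0]^2}W'(\phi)\to f(1;a(s))+\tfrac14\iint_{[-1,0]^2}W'\big(f(\tau;a(s))\big)=a(s).
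\]
The equality is the integral form of Eq.~(\ref{ode}). Hence $\Delta G:=G-2+a(s)\to0$. This convergence is locally uniform for $\xi,\eta>0$, and by (\ref{side}) it holds in every $L^p$, $p<\infty$, on bounded squares with a corner at the origin.

The function $z=\phi-f-\Delta G$ satisfies
\[
z=-\tfrac14\iint_{[0,\xi]\times[0,\eta]}\big[W'(f+z+\Delta G)-W'(f)\big].
\]
On such a square, as long as $|z|\le1$, this gives $|z|\le o(1)+C\iint|z|$. By Gronwall's inequality and continuity, $z\to0$ uniformly. Thus $\phi\to f$ locally uniformly in the open cone, and $W(\phi)\to W(f)$ in $L^1$ on the square.

It remains to treat
\[
\Phi(\xi,\eta)=\Phi(\xi,0)+\Phi(0,\eta)+\tfrac12\iint_{[0,\xi]\times[0,\eta]}W(\phi).
\]
Integration by parts, (\ref{dP}) and (\ref{supp}) give
\[
\Phi(\xi,0)=\tfrac12\int_0^\xi P_+(\xi',0)\,d\xi'=\tfrac12\int_{-\infty}^0\xi\,W(\phi(\xi,\eta'))\,d\eta'+\int_0^\xi\xi'\phi_\xi^2(\xi',0)\,d\xi' .
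\]
This is at most the integral of $\omega$ along the broken null line from $(\xi,-\infty)$ through $(\xi,0)$ to the origin. Since $\omega$ is closed in the left wedge, that integral equals $\int_{x<0}|x|u(0,x)\,dx\le C\delta$. In the same way $\Phi(0,\eta)\le C\delta$.

So $\Phi$ converges to $\Phi_0(\tau)=\frac12\iint W(f)$. This function satisfies $(\tau\Phi_0')'=2\tau W(f)=(\tau^2H)'$, whence $\Phi_0'=\tau H$.
\end{proof}

\subsection{Survival of the new domains}

In this subsection $\phi$ is any smooth solution that equals a vacuum for large $|x|$. All constants are absolute. In particular, they do not depend on the total energy.

\begin{lemma}\label{L4}
If $\tau_0$ is large and $g(\tau_0,\theta)\le2$, then
\[
g(\tau,\theta)\le g(\tau_0,\theta)+C\tau_0^{-1/20}\qquad\text{for all }\tau\ge\tau_0 .
\]
\end{lemma}

\begin{proof}
Boost to $\theta=0$ and use the coordinates $(t,x)$. By summation over dyadic intervals, it suffices to show that for large $t_0$ the bound $\Phi(t_0,0)\le3t_0$ implies
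\begin{equation}\label{dyadic}
\Phi(t,0)/t\le\Phi(t_0,0)/t_0+Ct_0^{-1/20},\qquad t_0\le t\le2t_0 .
\end{equation}
This would follow from $\Phi_{tt}=-S$ if the pressure were nonnegative. The idea is to use the pressure only at points of low energy density, where its average is almost nonnegative.

In the future cone $\Phi$ is nonnegative, and it is concave and nondecreasing in each of $\xi$ and $\eta$. Hence $0\le\Phi\le27t_0$ for $0\le\xi,\eta\le3t_0$. Put
\[
\ell=t_0^{1/5},\qquad\lambda=t_0^{9/10},\qquad d=6t_0^{19/20}.
\]
A subscript $\ell$ denotes convolution with a smooth probability density, rescaled to be supported in $|t|,|x|\le\ell$. For $2d\le t\le2t_0+2d$ define
\[
F(t)=\min_{|x|\le d}\big[\Phi_\ell(t,x)+x^2/\lambda\big].
\]
Monotonicity of $\Phi$ gives
\begin{equation}\label{sandwich}
0\le\Phi(t-2d,0)\le F(t)\le\Phi(t+d,0).
\end{equation}

A minimizer $x_*$ satisfies $x_*^2\le27t_0\lambda=\frac34d^2$. We may therefore compare it with $x_*\pm10\ell$. Since $\Phi_{xx}=-u$, this gives
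\[
\int_{|y|\le5\ell}u_\ell(t,x_*+y)\,dy\le40\ell/\lambda .
\]
Thus, at some time within $\ell$ of $t$, the interval $|x-x_*|\le4\ell$ carries energy at most $40\ell/\lambda$. By the local energy inequality, the same bound holds on $|x-x_*|\le2\ell$ at all times within $\ell$ of $t$. On this box $w^2\le C\ell/\lambda$, where $w$ is the deviation of $\phi$ from one of the vacua.

Equation (\ref{eq}) gives
\[
S=\phi_x^2+\tfrac14(\partial_t^2-\partial_x^2)w^2+\big(\tfrac12wW'-W\big),
\]
and the last term is $O(|w|^3)$. Moving the derivatives onto the convolution kernel, we find
\[
\partial_t^2\Phi_\ell(t,x_*)=-S_\ell(t,x_*)\le C\big[(\ell\lambda)^{-1}+(\ell/\lambda)^{3/2}\big]\le\kappa:=Ct_0^{-21/20}.
\]
So at every point the continuous function $F-\kappa t^2$ is touched from above by a smooth function with negative second derivative. It is therefore concave. Apply concavity at the points $2d<t_0-d<t+2d$ and use (\ref{sandwich}):
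\[
\Phi(t,0)\le F(t+2d)\le\frac{t}{t_0-3d}\,\Phi(t_0,0)+C\kappa t_0^2 .
\]
This proves (\ref{dyadic}).
\end{proof}

\begin{lemma}\label{L5}
Let $\tau_0$ be large. Suppose that $g\le1.27$ and $\phi<0.9$ for $\tau_0\le\tau\le2\tau_0$, $|\theta|\le130$. Then $\phi<0.9$ for all $\tau\ge\tau_0$, $|\theta|\le1$.
\end{lemma}

\begin{proof}
Here $o(1)$ denotes a quantity that tends to zero as $\tau_0\to\infty$, uniformly in the solution. By Lemma~\ref{L4}, $g\le1.28$ for all $\tau\ge\tau_0$, $|\theta|\le130$.

We construct successively shorter intervals $[\alpha,\beta]\subset[-130,130]$. Each comes with a time $\tau'\ge2\tau_0$ and numbers $\gamma_\alpha,\gamma_\beta\le1.28$ such that
\begin{gather*}
\phi<0.9\quad\text{for }\tau_0\le\tau<\tau',\ \alpha\le\theta\le\beta,\\
g(\tau,\alpha)\le\gamma_\alpha,\quad g(\tau,\beta)\le\gamma_\beta\quad\text{for }\tau\ge\tau'.
\end{gather*}
Start with $[-130,130]$, $\tau'=2\tau_0$ and $\gamma_\alpha=\gamma_\beta=1.28$. If $\phi<0.9$ in the whole sector $\tau\ge\tau_0$, $\alpha\le\theta\le\beta$, we stop. Otherwise we show, assuming $\beta-\alpha\ge4$, that one endpoint can be moved inward by $0.02$ while its bound is lowered by $0.0002$.

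Increase $\tau'$ to the first value at which $\phi=0.9$ somewhere in the sector. Boost so that this point is $(t,x)=(\tau',0)$. The function $\Psi(x)=\Phi(\tau',x)$ is concave and nonnegative on $|x|\le\tau'$, with $\Psi''=-u$. Write $\Psi(0)=\gamma\tau'$, so that $\gamma\le1.28$. Concavity and nonnegativity give
\[
|\Psi'(0)|\le\gamma,\qquad \int_{-200}^{200}u(\tau',x)\,dx\le2\gamma+o(1)\le2.56+o(1).
\]
Since $200\,W(0.9)>3.6$, each of the segments $[-200,0]$ and $[0,200]$ contains a point where $|\phi|>0.9$. Apart from $x=0$, the points of these segments have $\tau_0\le\tau<\tau'$. If a segment lies in the sector, it therefore contains a point where $\phi<-0.9$, and its energy is at least
\[
\int_{-0.9}^{0.9}(1-\phi^2)\,d\phi=1.314 .
\]
This cannot hold for both segments. Their rapidity extent is $o(1)$, so exactly one of them lies in the sector, say the left one, and $\beta=o(1)$ in the present frame.

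The point $(\tau',0)$ is in the causal past of the point with $\tau=\tau'e^\beta$, $\theta=\beta$. Hence $\gamma\le\gamma_\beta+o(1)$. The energy of the left segment gives $\Psi'(-200)\ge1.314-\gamma$. Let $\Delta=0.02-\beta$. By concavity,
\[
\Psi(-\tau'\tanh\Delta)\le\gamma\tau'-(1.314-\gamma)\tau'\tanh\Delta+O(1).
\]
This point has rapidity $\beta-0.02$ and proper time $\tau'/\cosh\Delta\in[\tau_0,\tau']$. There
\[
g\le\gamma\cosh\Delta-(1.314-\gamma)\sinh\Delta+o(1)\le\gamma-0.0004+o(1).
\]
By Lemma~\ref{L4}, $g(\tau,\beta-0.02)\le\gamma_\beta-0.0002$ for all $\tau\ge\tau'$. This completes the step.

Since $g\ge0$, each endpoint moves at most $6400$ times, hence by at most $128$. The interval always contains $[-2,2]$ in the original frame, and the procedure must stop.
\end{proof}

\subsection{The number of pairs}

\begin{proof}[Proof of Theorem~\ref{main}]
First consider the solutions $\phi^{\delta,T}$ and the points $s_k$ of (c). For odd $k$ the outgoing value is $2-a(s_k)=-e^{-2}$. By Lemma~\ref{L1} and the symmetry $f\mapsto-f$, the limit of $\phi$ in Lemma~\ref{L3} is negative. The limit of $g$ is below $1.26$ for all large $\tau$. For even $k$ these limits are $1$ and $0$.

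Fix $\tau_0$ large and then take $\delta$ small. In the frame of rapidity $s_k/\delta$, Lemma~\ref{L5} applies to $(-1)^{k+1}\phi$, for every $k$ and every $T$. Hence $(-1)^k\phi>-0.9$ in $\Sigma_k$. There $W\ge|\phi-(-1)^k|^2/200$, which gives (\ref{domains}).

Now fix $\delta$ and let $T\to\infty$. By (\ref{in2}) the energies are bounded, so the solutions are uniformly bounded and equicontinuous. A subsequence converges locally uniformly to a solution $\phi^\delta$, whose energy is finite by lower semicontinuity. All our pointwise estimates are uniform in $T$ and pass to the limit. Thus (\ref{in1}) and (\ref{in2}) give (a), Lemmas~\ref{L3} and \ref{L1}(i) give (b), and the preceding paragraph gives (c).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Take an even profile with one hump of height $a_*$, and fix a small $\delta$. By (\ref{in2}), for large $T$ the smooth solution $\phi^{\delta,T}$ satisfies $|\phi-1|\le\epsilon$ for $-T\le t\le-T+\Lambda$. The integral of $|\phi+1|^2+\phi_x^2$ across $\Sigma_1$ stays bounded while the width of $\Sigma_1$ grows. So at some late time $\Sigma_1$ contains an interval of length $\Lambda$ on which $|\phi+1|\le\epsilon$.

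Shift time by $T$, call that late time $t_1$, and let $u_*$ be the maximum of $u$ for $0\le t\le t_1$. During this time the solution differs from $1$ only on a bounded interval. Place $n$ translates of its initial data symmetrically and sufficiently far apart. They evolve independently up to $t_1$, so neither $u_*$ nor $t_1$ depends on $n$.
\end{proof}

\section{Conclusions}\label{Sec:IV}

The production of kinks from waves, observed numerically in \cite{Dutta,RS,Askari}, has been established for the $\phi^4$ equation itself. The initial amplitude can be arbitrarily small, the number of pairs can be arbitrarily large, and the pairs survive for all time. The prediction uses only the incoming profile, whereas $u_{\max}$ is known only after the collision has been computed. The effect rests on the asymmetry of the $\phi^4$ well. For the sine-Gordon equation the analogous reflection maps the basin of the vacuum onto itself, as its integrability would suggest.

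Three limitations should be noted. First, Theorem~\ref{main} gives a lower bound on the number of permanent pairs. It does not exclude further pairs, and it does not assert that each transition relaxes to the exact kink shape. Second, the construction uses a wide range of rapidities, and we have not tried to minimize its energy. Third, Corollary~\ref{cor} concerns a finite observation time and many separate collisions. It shows that Eq.~(\ref{rule}) is not a general law, but it does not contradict the simulations of \cite{Askari} within their two-parameter family.

\end{document}
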